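\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\PP{\mathcal{P}}
\def\W{\mathcal{W}}
\def\M{\mathcal{M}}
\def\d{\,\mathrm{d}}
\DeclareMathOperator{\meas}{meas}

\title[The Circle Problem for Almost Every Analytic Oval]{The Extreme Values in The Circle Problem for Almost Every Analytic Oval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain an asymptotic formula for the largest and the smallest values of the lattice point error term of almost every real-analytic oval. On every long dyadic interval of radii $R$, these values are explicit multiples of $R^{1/2}(\log R)^{1/4}$, and the constants depend on the oval only through its affine perimeter. We also determine how often each fraction of the maximum is exceeded. Thus the random model behind the conjectures of Soundararajan and Lamzouri is accurate for these ovals all the way to the extreme. For a residual set of analytic ovals, on the other hand, it fails by a power of $\log R$.
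\end{abstract}

\maketitle

\section{Introduction}
Let $r(n)$ count the representations of $n$ as a sum of two squares, and write
\[\sum_{n\leq x} r(n)=\pi x+P(x).\]
The Gauss circle problem is to find the true size of $P(x)$. Hardy conjectured that $P(x)\ll x^{1/4+\epsilon}$, and Cen, Gao, Zhang and Zhang \cite{CGZZ} have recently reached the exponent $209/670$. In the other direction, Soundararajan \cite{So} proved\footnote{We write $\log_k$ for the $k$-fold iterated logarithm, $e(x)=e^{2\pi ix}$ and $y_+=\max(y,0)$.}
\[P(x)=\Omega\left((x\log x)^{1/4}(\log_2x)^{\frac34(2^{1/3}-1)}(\log_3x)^{-5/8}\right).\]
By the resonance method, Mahatab \cite{Ma} and Sourmelidis \cite{Sou} raised the exponent $-5/8$ to $-3/8$, and Lamzouri \cite{La2} then removed the last factor altogether. The divisor problem has a parallel history.

Lamzouri's bound is expected to be sharp. The evidence is a random model, in which the rationally independent frequencies of the Vorono\"i series receive independent uniform phases \cite{HB,So}. On this basis Lamzouri \cite{La1} conjectured that his order of magnitude is attained, with both signs, on every long dyadic interval, and is never exceeded. He confirmed the model for values of $P(x)/x^{1/4}$ up to $(\log_2x)^{1/4+o(1)}$, which is far below the predicted maximum.

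The same questions may be asked for other curves. By an \emph{oval} we mean a compact convex set $\D\subset\R^2$ whose support function $h(\theta)=\max_{x\in\D}x\cdot(\cos\theta,\sin\theta)$ is smooth and positive, and whose radius of curvature $\rho=h+h''$ is positive. Its error term and its affine perimeter are
\[P_\D(R)=\#(\Z^2\cap R\D)-\operatorname{area}(\D)R^2,\qquad \mathcal A=\int_0^{2\pi}\rho(\theta)^{2/3}\d\theta .\]
For every oval, Huxley \cite{Hu} proved $P_\D(R)\ll R^{131/208+\epsilon}$, Nowak \cite{No} proved $P_\D(R)=\Omega(R^{1/2}(\log R)^{1/4})$, and Bleher \cite{Bl} proved that $P_\D(R)/\sqrt R$ has a limiting distribution.

We show that for almost every oval the random model predicts the extreme values correctly, including the constant. Let $h_0$ be any smooth real $2\pi$-periodic function, let $\xi_k,\eta_k$ be independent standard Gaussian variables, and put
\begin{equation}\label{eq:h}
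h(\theta)=h_0(\theta)+\sum_{k\geq0}c_k(\xi_k\cos k\theta+\eta_k\sin k\theta).
\end{equation}
We assume that $c_k$ decays faster than every power of $k$, and that $c_k\geq e^{-\sigma(k+1)}$ for some $\sigma>0$. If $h_0$ is analytic and equality holds, then $h$ is almost surely analytic. To define the constants, let
\[g(x)=\frac1\pi\sum_{r\geq1}\frac{\cos(2\pi rx-3\pi/4)}{r^{3/2}},\qquad \Lambda(s)=\log\int_0^1e^{sg(x)}\d x,\]
and
\[\kappa_\pm=4\left(\frac{4}{3\pi^2}\int_0^\infty\frac{\Lambda(\pm s)}{s^{7/3}}\d s\right)^{3/4}.\]
Since $g$ is continuous with mean zero, $0\leq\Lambda(s)\ll\min(s^2,|s|)$, and the integrals converge.

\begin{thm}\label{thm:max}
Almost surely, if \eqref{eq:h} is the support function of an oval $\D$, then for each choice of sign
\[\sup_{X\leq R\leq 2X}\frac{\pm P_\D(R)}{\sqrt R}\sim\kappa_\pm\,\mathcal A^{3/4}(\log X)^{1/4}\qquad (X\to\infty).\]
\end{thm}

In particular, these ovals satisfy the analogue of Hardy's conjecture, and Nowak's $\Omega$-bound is best possible. As $h_0$ is arbitrary, the conclusion is prevalent, in the sense of \cite{HSY}, among smooth ovals and among ovals analytic in any given strip. Taking $h_0=1$ gives analytic examples arbitrarily close to the disc. We stress that the theorem does not apply to the disc itself, and that the conjectures for $P(x)$ and for the divisor problem remain open. The power of $\log_2x$ in those problems comes from the multiplicities of the frequencies, which a typical oval does not have.

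Below the maximum, the model also predicts how often each value is exceeded.

\begin{thm}[Frequency of Large Values]\label{thm:tail}
Almost surely, if \eqref{eq:h} is the support function of an oval $\D$, then for each sign and every $0<t<1$,
\[\meas\left\{R\in[X,2X]:\frac{\pm P_\D(R)}{\sqrt R}>t\,\kappa_\pm\,\mathcal A^{3/4}(\log X)^{1/4}\right\}=X^{1-t^4+o(1)}.\]
\end{thm}

An exceptional set is unavoidable, even for the order of magnitude and even among analytic ovals. Let $\mathcal H_\sigma$ be the Hilbert space of real functions $h$ with $|h|_\sigma^2=\sum_{k\in\Z}e^{2\sigma|k|}|\widehat h(k)|^2<\infty$. The support functions of ovals form an open subset of $\mathcal H_\sigma$.

\begin{thm}[Exceptional Ovals]\label{thm:baire}
For a residual set of the ovals in $\mathcal H_\sigma$,
\[P_\D(R)=\Omega_\pm\left(R^{1/2}\Big(\frac{\log R}{\log_2R}\Big)^{1/2}\right).\]
\end{thm}

Let $\PP$ be the set of primitive vectors of $\Z^2$, let $\theta_n\in(-\pi,\pi]$ be the argument of $n$, and let $\lambda_n=|n|h(\theta_n)$. By Poisson summation, $P_\D(R)/\sqrt R$ is represented by the series
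\[\sum_{n\in\PP}\frac{\rho(\theta_n)^{1/2}}{|n|^{3/2}}\,g(R\lambda_n).\]
We have to show that the terms with $|n|^2$ beyond a large multiple of $\log R$ are negligible for \emph{every} $R$, and that the remaining terms behave independently. For an analytic oval only about $\sigma^{-1}\log R$ of the modes in \eqref{eq:h} are visible at the scale $1/R$. There are therefore fewer random parameters than relevant frequencies, and independence cannot come from linear algebra alone.

For the long frequencies we use a form of the broad--narrow decomposition of Bourgain and Guth \cite{BG}. We combine it with the principle, familiar from Prony's and Vinogradov's methods, that well separated points are determined by their moments. For the short frequencies we discard a small sector of directions and use the growth of Chebyshev polynomials at its edge, in the spirit of work on polynomials with small integer coefficients \cite{BEK}. Rough random curves were used earlier by Sinai and by Major \cite{Maj} to study lattice points in thin strips.

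The next section treats the underlying exponential sums. Theorems~\ref{thm:max}--\ref{thm:baire} are proved in Section~\ref{sec:applications}.

\section{Large Values of Exponential Sums}
In this section and the next, $h$ is given by \eqref{eq:h} and need not be a support function. Distances between arguments are measured on $\R/2\pi\Z$. Considering the determinant of $n$ and $n'$ gives
\begin{equation}\label{eq:sep}
|\theta_n-\theta_{n'}|\geq N^{-2}\qquad\text{for distinct } n,n'\in\PP\text{ of length at most }N.
\end{equation}

\subsection{Gaussian Averages}
For a finite real signed measure $\nu$ on the circle, define the norm
\[\|\nu\|^2=\sum_{k\geq0}c_k^2\left|\int e^{ik\theta}\d\nu\right|^2 .\]
The variable $\int h\d\nu$ is Gaussian with variance $\|\nu\|^2$, so
\begin{equation}\label{eq:gauss}
\left|\E\,e\Big(\int h\d\nu\Big)\right|=\exp\left(-2\pi^2\|\nu\|^2\right).
\end{equation}
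If $Q$ is a trigonometric polynomial of degree at most $J$, where $J\geq1$, then the lower bound on $c_k$ gives
\begin{equation}\label{eq:test}
\left|\int Q\d\nu\right|\leq(2J+1)e^{\sigma(J+1)}\|Q\|_\infty\|\nu\|\leq C^J\|Q\|_\infty\|\nu\|,
\end{equation}
with $C=C(\sigma)$. To a finitely supported integer vector $b=(b_n)_{n\in\PP}$ we attach the measure $\nu_b=\sum_n b_n|n|\delta_{\theta_n}$, for which $\int h\d\nu_b=\sum_nb_n\lambda_n$.

\subsection{Near Relations Among the Frequencies}
Our first lemma applies to all the short frequencies outside a small sector.

\begin{lem}\label{lem:edge}
Let $0<\omega<1$, and let $N$ be large in terms of $\omega$. Suppose that $b\neq0$ is supported on those $n\in\PP$ with $|n|\leq N$ and $|\theta_n|\leq\pi-\omega$, and that $|b_n|\leq N^3$ for all $n$. Then
\[\|\nu_b\|\geq\exp(-CN\log N),\qquad C=C(\sigma,\omega).\]
\end{lem}
\begin{proof}
Let $\theta^*$ be the largest $\theta_n$ with $b_n\neq0$. Put $\theta_0=\theta^*+\omega-N^{-2}$ and
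\[x(\theta)=\frac{1+\cos(\theta-\theta_0)}{1+\cos\omega}.\]
By \eqref{eq:sep}, every other atom of $\nu_b$ is at distance at least $\omega$ from $\theta_0$, so $0\leq x\leq1$ at those atoms. On the other hand $x(\theta^*)\geq1+cN^{-2}$ with $c=c(\omega)>0$.

Let $Q(\theta)=T_J(x(\theta))$, where $T_J$ is the Chebyshev polynomial. Then $|Q|\leq1$ at the other atoms, $Q(\theta^*)\geq\frac12e^{c'J/N}$ with $c'=c'(\omega)>0$, and $\|Q\|_\infty\leq3^J$. The total variation of $\nu_b$ is $O(N^6)$, and the atom at $\theta^*$ has mass at least $1$ in absolute value. Hence $|\int Q\d\nu_b|\geq1$ for some $J\ll_\omega N\log N$, and \eqref{eq:test} finishes the proof.
\end{proof}

The second lemma applies to frequencies of any length, provided that they come in separated pairs.

\begin{lem}\label{lem:prony}
Divide the circle into equal arcs of length $\phi\leq1$, and let $I_1,\dots,I_m$ be pairwise non-adjacent arcs among them. Let $n_i,n_i'\in\PP$ have arguments in $I_i$ and lengths in $[N/8,N]$. Put
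\[\nu=\sum_{i=1}^m\left(|n_i|\delta_{\theta_{n_i}}-|n_i'|\delta_{\theta_{n_i'}}\right),\qquad \Gamma=C^m(m\phi)^{2-2m}\|\nu\|,\]
where $C=C(\sigma)$ is sufficiently large. Then for every $i$,
\[N|\theta_{n_i}-\theta_{n_i'}|\leq\Gamma\qquad\text{and}\qquad\big||n_i|-|n_i'|\big|\leq\Gamma/\phi.\]
\end{lem}
\begin{proof}
Regard $z_j=n_j/|n_j|$ and $z_j'=n_j'/|n_j'|$ as complex numbers, and $\nu$ as a measure on $|z|=1$. Fix $i$ and let
\[Q(z)=\prod_{j\neq i}(z-z_j)(z-z_j').\]
The $t$-th nearest of the other arcs is at distance at least $t\phi/2$ from $I_i$, and $(m-1)!\geq(m/e)^{m-1}$. So $|Q(z_i)|$ and $|Q(z_i')|$ are at least $(m\phi/(\pi e))^{2m-2}$, while $|Q|\leq4^m$ on the circle. Now
\begin{align*}
\int(z-z_i)Q(z)\d\nu&=-|n_i'|(z_i'-z_i)Q(z_i'),\\
\int Q(z)\d\nu&=|n_i|Q(z_i)-|n_i'|Q(z_i').
\end{align*}
By \eqref{eq:test}, both integrals have modulus at most $C_1^m\|\nu\|$ with $C_1=C_1(\sigma)$. The first identity gives the first claim.

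Every zero of $Q$ is at distance at least $2\phi/\pi$ from $z_i$, and $|z_i-z_i'|\leq\phi$. Therefore
\[\left|\frac{Q(z_i')}{Q(z_i)}-1\right|\leq\Big(1+\frac{\pi|z_i-z_i'|}{2\phi}\Big)^{2m}-1\leq C_2^m\frac{|z_i-z_i'|}{\phi}\]
with $C_2$ absolute. Dividing the second identity by $Q(z_i)$ and using the first claim, we obtain the second claim after enlarging $C$.
\end{proof}

From Lemma~\ref{lem:prony} we will deduce the following bound, which holds for all $R$ at once.

\begin{thm}\label{thm:main}
There are absolute constants $\delta>0$ and $B$ for which the following holds almost surely. For all $R\geq2$, all $1\leq N\leq R^{0.51}$, and all smooth functions $w$ supported in $\{x\in\R^2:1/4\leq|x|\leq1\}$,
\[\sum_{n\in\PP}w(n/N)\,e(R\lambda_n)\ll\|w\|_{C^B}\,N^2\Big(\frac{\log R}{N^2}\Big)^{1/4+\delta}.\]
The implied constant depends on $h$, but not on $R$, $N$ or $w$.
\end{thm}

\begin{rmk}
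No factor $R^\epsilon$ or $\log R$ is lost here. The bound is non-trivial as soon as the number of terms exceeds a large multiple of $\log R$, and this is what allows us to find the constant in Theorem~\ref{thm:max}.
\end{rmk}

\section{Proof of Theorem~\ref{thm:main}}
Throughout this section $1/\epsilon$ is a large absolute integer, and the constants in $O(\epsilon)$ are absolute. Let $T$ and $N$ be powers of two with $N\leq3T^{0.51}$, and define $L$, $K$ and $A$ by
\[L=\log T,\qquad K=N^2/L,\qquad T=K^A.\]
We assume that $T$ and $K$ are large in terms of $\sigma$ and $\epsilon$. Then $K\leq T^{1.02}$, so $A\geq0.98$. For a given $k\in\Z^2$ and an arc $I$, put
\[S_I(R)=\sum_{\substack{n\in\PP,\ \theta_n\in I\\ N/8\leq|n|\leq N}}e\Big(R\lambda_n+\frac{k\cdot n}{4N}\Big),\]
and write $S(R)$ for this sum when $I$ is the whole circle.

Divide the circle into $L_0=\lceil L\rceil$ equal half-open arcs, which we call the arcs of level $0$. Divide each arc of level $l-1$ into $q=\lceil K^\epsilon\rceil$ equal arcs of level $l$. For $u=l\epsilon\leq1$, an arc of level $l$ has length $\phi$ with
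\[K^{-u}/L\leq\phi\leq2\pi K^{-u}/L.\]
By \eqref{eq:sep}, the corresponding sum $S_I$ has at most $8K^{1-u}$ terms.

When $0<u\leq0.251$, let $m=m(u)$ be the largest integer such that
\begin{equation}\label{eq:m}
m\leq8A\qquad\text{and}\qquad(2m-3)u\leq0.99A,
\end{equation}
and put $y=(2m-2)u-0.99A$. Then $m\geq\max(3,A)$ and $y\leq u$. In particular $m\phi\geq K^{-u}/\log K$. Since $K^m\leq T^8$, factors of the form $L^{O(1)}$, $C(\sigma,\epsilon)^m$, $(\log K)^{O(m)}$ and $K^{O(\epsilon m)}$ are all $T^{O(\epsilon)}$.

We begin with a multilinear mean value estimate.

\begin{lem}\label{lem:mean}
Let $I_1,\dots,I_m$ be pairwise non-adjacent arcs of level $l$, where $0<u=l\epsilon\leq0.251$ and $m=m(u)$. For $T\leq R\leq2T$,
\[\E\prod_{i=1}^m|S_{I_i}(R)|^2\leq T^{O(\epsilon)}K^{m(1-u)+y_++(y+u)_+}.\]
\end{lem}
\begin{proof}
By \eqref{eq:gauss}, the left side is at most
\[\sum_{n_1,\dots,n_m}\ \sum_{n_1',\dots,n_m'}\exp\left(-2\pi^2T^2\|\nu\|^2\right),\]
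with $n_i$, $n_i'$ and $\nu$ as in Lemma~\ref{lem:prony}. Fix one of the at most $(8K^{1-u})^m$ tuples $(n_i)$. The tuples $(n_i')$ with $\|\nu\|>L/T$ contribute less than $1$ in total, so it remains to count those with $\|\nu\|\leq L/T$.

For these tuples the quantity $\Gamma$ of Lemma~\ref{lem:prony} satisfies
\[\Gamma\leq T^{O(\epsilon)}K^{(2m-2)u-A}\leq T^{O(\epsilon)}K^{y},\qquad \Gamma/\phi\leq T^{O(\epsilon)}K^{y+u}.\]
Thus $n_m'$ lies in an annular sector about $n_m$ whose sides are bounded by these two quantities. This leaves at most $T^{O(\epsilon)}K^{y_++(y+u)_+}$ choices for $n_m'$.

Suppose that $(n_i')$ and $(n_i'')$ are two such tuples with $n_m'=n_m''$. The difference of their measures has norm at most $2L/T$ and involves only $m-1$ arcs. Applying Lemma~\ref{lem:prony} to it and using \eqref{eq:m}, we get
\[|n_i'-n_i''|\leq T^{O(\epsilon)}K^{(2m-3)u-A}\leq T^{-0.01+O(\epsilon)}<1\]
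for all $i<m$. So $n_m'$ determines the tuple, and the lemma follows.
\end{proof}

By a \emph{cluster} of level $l\geq1$ we mean a set of $m=m(l\epsilon)$ pairwise non-adjacent arcs of level $l$, all contained in the union of $s=\lceil\epsilon m\rceil$ arcs of level $l-1$. As $L/s\leq\epsilon^{-1}\log K$, the number of clusters of level $l$ is at most
\begin{equation}\label{eq:clusters}
\binom{L_0q^{l-1}}{s}\binom{sq}{m}\leq\Big(\frac{2\pi eLK^u}{s}\Big)^s(eq)^m\leq K^uT^{O(\epsilon)}.
\end{equation}
The next lemma, which is deterministic, shows that a large sum is large on every arc of some cluster. Let $\tau=K^{3/4-2\epsilon}$.

\begin{lem}\label{lem:broad}
For each $R$, either $S(R)\ll_\epsilon N^2K^{-1/4-\epsilon}$, or there is a cluster of some level $l$, with $0<l\epsilon\leq0.251$, all of whose arcs satisfy $|S_I(R)|\geq\tau$.
\end{lem}
\begin{proof}
Call an arc \emph{heavy} if it and all its ancestors satisfy $|S_I(R)|\geq\tau$. Let $H_l$ be the number of heavy arcs of level $l$. The trivial bound $8K^{1-l\epsilon}$ shows that $H_l=0$ when $l\epsilon>0.251$. Put $D=2/\epsilon$.

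Suppose first that $H_l\leq L_0D^l$ for all $l$. The circle is the disjoint union of the non-heavy arcs which have level $0$ or have a heavy parent. There are $O_\epsilon(Lq)$ of these, and each has $|S_I(R)|<\tau$. So $S(R)\ll_\epsilon Lq\tau\ll N^2K^{-1/4-\epsilon}$.

Otherwise, let $l$ be the first level with $H_l>L_0D^l$. Then $l\geq1$. Choose $L_0D^{l-1}$ arcs of level $l-1$, including all the heavy ones. On average they have more than $D$ heavy children. Since $s\leq m\leq L_0$, some $s$ of them together contain at least $sD\geq2m$ heavy children. Arrange $2m$ of these children in cyclic order and keep every second one. This gives the required cluster.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
For each level $l$ with $0<u=l\epsilon\leq0.251$, take a grid in $[T,2T]$ of spacing $K^{u-1/4-3\epsilon}/N$. It has at most $K^{A+3/4-u}T^{O(\epsilon)}$ points. Let $\mathcal E(T,N,k,l)$ be the event that, at some grid point, all arcs of some cluster of level $l$ satisfy $|S_I|\geq\tau/2$. By Markov's inequality, Lemma~\ref{lem:mean} and \eqref{eq:clusters}, its probability is at most $T^{O(\epsilon)}K^\mu$, where
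\[\mu=A+\tfrac34+y_++(y+u)_+-m\left(\tfrac12+u\right).\]
We claim that $\mu\leq-A/20$. If $m=\lfloor8A\rfloor$, then $y_++(y+u)_+\leq3u\leq mu$, and so
\[\mu\leq A+\tfrac34-\tfrac12(8A-1)\leq-A.\]
If $m<\lfloor8A\rfloor$, then $(2m-1)u>0.99A$, so $|y|\leq u$. In this case
\[m\left(\tfrac12+u\right)=\tfrac12+u+(0.99A+y)\Big(\frac1{4u}+\frac12\Big)\geq\tfrac12+u+1.49(0.99A+y),\]
and hence, as $A\geq0.98$,
\[\mu\leq-0.475A+\tfrac14+y_+-0.49y\leq-0.475A+0.38\leq-A/20.\]

Thus each event has probability at most $T^{-1/20+O(\epsilon)}$. We sum over $l$, over $|k|\leq K^\epsilon$, and over the powers of two $N$ and $T$. The sum converges if $\epsilon$ is small. By the Borel--Cantelli lemma, almost surely none of these events occurs once $T$ is large.

Fix such an $h$. For an arc of level $l$ we have $|S_I'(R)|\leq16\pi\|h\|_\infty NK^{1-u}$. If $K^\epsilon\geq32\pi\|h\|_\infty$, then moving $R$ to the nearest grid point changes $S_I$ by at most $\tau/2$. The second alternative of Lemma~\ref{lem:broad} is therefore impossible, and
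\begin{equation}\label{eq:S}
S(R)\ll N^2K^{-1/4-\epsilon}\qquad(T\leq R\leq2T,\ |k|\leq K^\epsilon).
\end{equation}
When $T$ or $K$ is bounded, \eqref{eq:S} is trivial. So it holds in all cases, with a constant depending on $h$.

Finally, let $R$, $N$ and $w$ be as in the theorem. Round $R$ down to a power of two $T$, round $N$ up to a power of two, and rescale $w$ accordingly. Then $w$ is supported in $1/8\leq|x|\leq1$. On $[-2,2]^2$ we expand $w(x)=\sum_kw_k\,e(k\cdot x/4)$, where $w_k\ll\|w\|_{C^B}(1+|k|)^{-B}$. We use \eqref{eq:S} for $|k|\leq K^\epsilon$ and the trivial bound $O(N^2)$ for the other $k$. The theorem follows with $\delta=\epsilon$ and $B=2+1/\epsilon$.
\end{proof}

\section{Applications}\label{sec:applications}
We will use the classical stationary phase formula of Hlawka and Herz \cite{Hl,He}. If $\D$ is an oval and $\xi$ has argument $\theta$ and length at least $1$, then
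\begin{equation}\label{eq:FT}
\begin{split}
\int_\D e(-x\cdot\xi)\d x=\frac{1}{2\pi|\xi|^{3/2}}\Big(&\rho(\theta)^{1/2}e\big(\tfrac38-|\xi|h(\theta)\big)\\
&+\rho(\theta+\pi)^{1/2}e\big(|\xi|h(\theta+\pi)-\tfrac38\big)\Big)+O(|\xi|^{-5/2}).
\end{split}
\end{equation}
The error is uniform when $h$ is bounded in $C^\infty$ and $\rho$ is bounded away from zero.

\subsection{Truncation of the Error Term}
From now on $T$ runs over the powers of $\sqrt2$, and $L=\log T$. For $T\leq R\leq2T$ put
\[F(R)=\frac{P_\D(R)}{R^{1/2}L^{1/4}}.\]
Let $\W$ be the set of non-negative, continuous, piecewise linear functions with rational vertices and rational values there, which are compactly supported in the plane slit along $(-\infty,0]$. This set is countable and does not depend on $h$. For a function $W$ of bounded support and $x=(x_n)_{n\in\PP}$ with $x_n\in\R/\Z$, define
\[Z_W(x)=\frac1L\sum_{n\in\PP}W\big(n/\sqrt L\big)g(x_n),\qquad G_W(R)=Z_W\big((R\lambda_n)_{n\in\PP}\big).\]
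Let $W_\infty(\xi)=\rho(\arg\xi)^{1/2}|\xi|^{-3/2}$.

\begin{lem}\label{lem:trunc}
Almost surely, if $h$ is the support function of an oval, there are $W_j\in\W$ with $W_j\leq W_\infty$, such that $W_j\to W_\infty$ almost everywhere and
\[\lim_{j\to\infty}\ \limsup_{T\to\infty}\ \sup_{T\leq R\leq2T}|F(R)-G_{W_j}(R)|=0.\]
\end{lem}
\begin{proof}
Let $\varphi\geq0$ be smooth, radial, supported in the unit disc, and of integral $1$. Put $\eta=T^{-1/2}$ and $\varphi_\eta=\eta^{-2}\varphi(\cdot/\eta)$. By Poisson summation and \eqref{eq:FT}, for $R\asymp T$,
\[\sum_{n\in\Z^2}(1_{R\D}*\varphi_\eta)(n)=\operatorname{area}(\D)R^2+\sqrt R\,U(R)+O(1),\]
where
\[U(R)=\frac1\pi\sum_{r\geq1}r^{-3/2}\sum_{n\in\PP}W_\infty(n)\,\widehat\varphi(\eta rn)\cos(2\pi rR\lambda_n-3\pi/4).\]
With $c=1/\min h$, the number $\#(\Z^2\cap R\D)$ lies between the smoothed counts at $R-c\eta$ and at $R+c\eta$. Since $U$ is trivially $O(T^{1/4})$, this gives
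\[U(R-c\eta)-O(1)\leq P_\D(R)/\sqrt R\leq U(R+c\eta)+O(1).\]

Let $\chi$ be smooth with $0\leq\chi\leq1$, equal to $1$ for $|x|\leq1/2$ and to $0$ for $|x|\geq1$. Fix $j\geq1$, and insert in $U$ the partition of unity
\[1=\chi\Big(\frac{n}{j\sqrt L}\Big)+\sum_{N}\Big(\chi\Big(\frac nN\Big)-\chi\Big(\frac{2n}N\Big)\Big),\qquad N=2^tj\sqrt L,\quad t\geq1.\]
The pairs $(r,N)$ with $rN>T^{0.505}$ contribute $O(1)$, by the rapid decay of $\widehat\varphi$. To the other pairs we apply Theorem~\ref{thm:main} at the radius $r(R\pm c\eta)$, whose logarithm is at most $2L$. The weights $W_\infty(x)\widehat\varphi(\eta rNx)(\chi(x)-\chi(2x))$ are uniformly bounded in $C^B$. So these pairs contribute
\[\ll\sum_{r\geq1}r^{-3/2}\sum_{t\geq1}L^{1/4}(2^tj)^{-2\delta}\ll j^{-2\delta}L^{1/4}.\]
In the remaining terms $|n|\leq j\sqrt L$. There we may drop the factor $\widehat\varphi(\eta rn)$ and the shift $\pm c\eta$ with total error $o(1)$, because $\sum_rr^{-3/2}\min(1,\eta r|n|)\ll(\eta|n|)^{1/2}$. Hence, uniformly in $R$,
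\[F(R)=G_{W}(R)+O(j^{-2\delta})+o(1),\qquad W=W_\infty\,\chi(\cdot/j).\]

Choose $W_j\in\W$ with $W_j\leq W$ and $\int(W-W_j)\leq2^{-j}$. Then $W_j\to W_\infty$ almost everywhere. The Riemann sums $L^{-1}\sum_{n\neq0}(W-W_j)(n/\sqrt L)$ tend to this integral, since the terms with $|n|\leq a\sqrt L$ contribute $O(\sqrt a)$. So $G_W-G_{W_j}=O(2^{-j})+o(1)$, and the lemma follows.
\end{proof}

\subsection{Comparison with the Random Model}
Let $p_W(v)$ be the probability that $Z_W(x)>v$ when the $x_n$ are independent and uniform. It depends on $T$.

\begin{lem}\label{lem:model}
Almost surely, for every $W\in\W$, all rational $v$ and rational $0<\epsilon<1/4$, and all sufficiently large $T$,
\begin{align}
\meas\{R\in[T,2T]:G_W(R)>v+\epsilon\}&\leq T^{1+\epsilon}p_W(v)+T^{-1/2},\label{eq:upper}\\
\meas\{R\in[T,T+T^{1-\epsilon}]:G_W(R)>v-\epsilon\}&\geq\tfrac12T^{1-\epsilon}p_W(v)-T^{2\epsilon}.\label{eq:lower}
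\end{align}
\end{lem}
\begin{proof}
By countability we may fix $W$, $v$ and $\epsilon$. Write $p=p_W(v)$. The function $Z_W$ depends only on the $x_n$ with $n$ in a set $\M$ of $O(L)$ vectors. These have length $O(\sqrt L)$ and satisfy $|\theta_n|\leq\pi-\omega$ for a fixed $\omega>0$.

Let $Y=(Y_n)_{n\in\M}$ have independent coordinates, each with the Fej\'er kernel of degree $\lfloor L\rfloor$ as its density. Let $\Phi(x)$ be the probability that $Z_W(x+Y)>v$. Then $\Phi$ is a trigonometric polynomial of degree at most $L$ in each variable, $0\leq\Phi\leq1$, and $\Phi$ has mean $p$.

Each $Y_n$ lies at distance more than $L^{-1/2}$ from $0$ with probability $O(L^{-1/2})$. For fixed $a>0$, the probability that this happens for more than $aL$ coordinates is at most $2^{|\M|}O(L^{-1/2})^{aL}\leq T^{-2}$. Taking $a$ small and using the uniform continuity of $g$, we obtain
\begin{equation}\label{eq:sandwich}
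1_{Z_W>v+\epsilon}-T^{-2}\leq\Phi\leq1_{Z_W>v-\epsilon}+T^{-2}.
\end{equation}

By Lemma~\ref{lem:edge}, every non-zero $b\in\Z^\M$ with all $|b_n|\leq2L$ satisfies
\[T^{-o(1)}\leq\|\nu_b\|\ll L^3.\]
Suppose that $R,R'\in[T,2T]$ and $T^\epsilon\leq|R-R'|\leq T^{1-\epsilon}$. If $b$ and $b'$ have entries bounded by $L$ and are not both zero, then the measure
\[R\nu_b+R'\nu_{b'}=R\nu_{b+b'}+(R'-R)\nu_{b'}\]
has norm at least $T^{\epsilon/2}$. Indeed, the first term dominates when $b+b'\neq0$, and otherwise only the second term is present. Put $\Phi_R=\Phi((R\lambda_n)_n)$. Since $\Phi$ has $\exp(O(L\log L))$ Fourier coefficients, each of modulus at most $1$, it follows from \eqref{eq:gauss} that
\[\E\,\Phi_R=p+O(T^{-10}),\qquad \E\,\Phi_R\Phi_{R'}=p^2+O(T^{-10}).\]
The first formula holds for all $R\in[T,2T]$.

By this formula and \eqref{eq:sandwich}, the left side of \eqref{eq:upper} has expectation at most $Tp+2/T$. So \eqref{eq:upper} fails with probability at most $T^{-\epsilon}$.

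For \eqref{eq:lower}, put $H=T^{1-\epsilon}$. We may assume that $Hp\geq T^{2\epsilon}$. The variable $\int_T^{T+H}\Phi_R\d R$ has mean $Hp+o(1)$. Using $\Phi_R\Phi_{R'}\leq\Phi_R$ when $|R-R'|<T^\epsilon$, we see that its variance is at most $2T^\epsilon Hp+o(1)$. It therefore exceeds $Hp/2$, except with probability $O(T^{-\epsilon})$, and then \eqref{eq:sandwich} gives \eqref{eq:lower}. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Size and Frequency of the Large Values}(Proof of Theorems~\ref{thm:max} and~\ref{thm:tail})

We treat the sign $+$. For the other sign, replace $g$ by $-g$ throughout. Fix an oval for which Lemmas~\ref{lem:trunc} and~\ref{lem:model} hold, and write $V_+=\kappa_+\mathcal A^{3/4}$.

Primitive vectors have density $6/\pi^2$. So for $W\in\W$ and $\beta\in\R$, as $T\to\infty$,
\begin{align*}
\frac1L\log\int e^{\beta LZ_W(x)}\d x&=\frac1L\sum_{n\in\PP}\Lambda\big(\beta W(n/\sqrt L)\big)\\
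&\longrightarrow\Psi_W(\beta):=\frac6{\pi^2}\int_{\R^2}\Lambda(\beta W(\xi))\d\xi.
\end{align*}
The limit is finite and differentiable on $\R$, with $\Psi_W'(0)=0$. By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, $Z_W$ therefore satisfies a large deviation principle with speed $L$ and rate $\Psi_W^*(v)=\sup_\beta(\beta v-\Psi_W(\beta))$. In particular, if $0<v<v'$ and $\Psi_W^*(v')$ is finite, then
\begin{equation}\label{eq:ldp}
T^{-\Psi_W^*(v')-o(1)}\leq p_W(v)\leq T^{-\Psi_W^*(v)+o(1)}.
\end{equation}

Let $W_j$ be as in Lemma~\ref{lem:trunc}, and let $\beta\geq0$. Since $\Lambda$ is increasing on $[0,\infty)$, dominated convergence gives
\[\Psi_{W_j}(\beta)\to\frac6{\pi^2}\int_0^{2\pi}\!\!\int_0^\infty\Lambda\big(\beta\rho(\theta)^{1/2}r^{-3/2}\big)\,r\d r\d\theta=\gamma\beta^{4/3},\]
where
\[\gamma=\frac{4\mathcal A}{\pi^2}\int_0^\infty\frac{\Lambda(s)}{s^{7/3}}\d s.\]
For $v>0$, only $\beta\geq0$ matters in the definition of $\Psi_{W_j}^*(v)$. The concave functions $\beta v-\Psi_{W_j}(\beta)$ converge there to a function tending to $-\infty$, so their suprema converge:
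\begin{equation}\label{eq:rate}
\Psi_{W_j}^*(v)\to\sup_{\beta\geq0}\big(\beta v-\gamma\beta^{4/3}\big)=\frac{27v^4}{256\gamma^3}=\Big(\frac v{V_+}\Big)^4.
\end{equation}

Now let $V>0$ be rational, and let $\epsilon>0$ be rational and small in terms of $V$. Take $W=W_j$ with $j$ so large that $|F-G_W|\leq\epsilon$ on $[T,2T]$ for all large $T$, and that the error in \eqref{eq:rate} is at most $\epsilon$ at $v=V\pm3\epsilon$. From \eqref{eq:upper} with $v=V-3\epsilon$ and \eqref{eq:ldp},
\begin{equation}\label{eq:finalupper}
\meas\{R\in[T,2T]:G_W(R)>V-2\epsilon\}\leq T^{1-((V-3\epsilon)/V_+)^4+3\epsilon}+T^{-1/2}.
\end{equation}
This set contains every $R$ with $F(R)>V$. From \eqref{eq:lower} with $v=V+2\epsilon$ and \eqref{eq:ldp},
\begin{equation}\label{eq:finallower}
\meas\{R\in[T,T+T^{1-\epsilon}]:F(R)>V\}\geq T^{1-((V+3\epsilon)/V_+)^4-3\epsilon}-T^{2\epsilon}.
\end{equation}

For large $X$, the interval $[X,2X]$ is covered by two of the intervals $[T,2T]$ and contains one of the intervals $[T,T+T^{1-\epsilon}]$, with $T\asymp X$ in each case. If $V<V_+$, then letting $\epsilon\to0$ in \eqref{eq:finalupper} and \eqref{eq:finallower} gives the exponent $1-(V/V_+)^4$. Since $\log T\sim\log X$ and the measure is monotone in $V$, Theorem~\ref{thm:tail} follows. So does the lower bound in Theorem~\ref{thm:max}.

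If $V>V_+$, choose $\epsilon$ so small that the right side of \eqref{eq:finalupper} is $O(T^{-a})$ for some $a>0$. Suppose that $F(R_0)>V$ for some $R_0\in[T,2T]$. The frequencies in $G_W$ are $O(\sqrt L)$ and $g$ is uniformly continuous, so $G_W(R)>V-2\epsilon$ whenever $|R-R_0|\leq1/L$. For large $T$ this contradicts \eqref{eq:finalupper}. Hence $F\leq V$ on all of $[T,2T]$, which proves the upper bound in Theorem~\ref{thm:max}.

\subsection{Exceptional Ovals}(Proof of Theorem~\ref{thm:baire})

It suffices to work, for each integer $C$, in the open set $\mathcal O$ of those $h\in\mathcal H_\sigma$ with $|h|_\sigma<C$, $\min h>1/C$ and $\min\rho>1/C$. The constants below depend only on $C$ and $\sigma$. Let $\psi\geq0$ be smooth, even and supported in $[-1,1]$, with integral $1$ and $\widehat\psi\geq0$. Let $N=c_1\log R/\log_2R$, where $c_1>0$ will be chosen last, and put
\[M_R(h)=\int\frac{P_\D(R+v/N)}{(R+v/N)^{1/2}}\,\psi(v)\d v.\]
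This is a continuous function of $h\in\mathcal O$. By Poisson summation and \eqref{eq:FT},
\[M_R(h)=\sum_{n\neq0}\alpha_n(h)\cos(2\pi R\lambda_n-3\pi/4)+O(1),\quad \alpha_n(h)=\frac{\rho(\theta_n)^{1/2}}{\pi|n|^{3/2}}\widehat\psi\Big(\frac{\lambda_n}N\Big).\]

Fix $h_1\in\mathcal O$ and a sign, and let $R$ be large. Let $h_2$ be the series \eqref{eq:h} with $h_0=0$ and $c_k=e^{-2\sigma(k+1)}$, and put $h=h_1+R^{-1/2}h_2$. For $E\geq1$ and $0<\omega<1$, let
\[\Sigma=\sum_{\substack{0<|n|\leq EN\\ |\theta_n|\leq\pi-\omega}}\alpha_n(h_1)\cos(2\pi R\lambda_n-3\pi/4),\]
where the $\lambda_n$ are the frequencies of $h$. Let $\M$ be the set of primitive vectors in this sum. Then $\sum_{n\in\M}\alpha_n(h_1)\geq c_2\sqrt N$, with $c_2>0$ independent of $E$ and $\omega$. If $|h_2|_\sigma\leq R^{1/4}$, then $h\in\mathcal O$, and trivial estimates give
\[M_R(h)=\Sigma+O\left((E^{-1}+\omega\sqrt E)\sqrt N+1\right).\]
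Choose first $E$ and then $\omega$ so that this error is less than $c_2\sqrt N/20$.

We now resonate over $h_2$, with the Riesz product
\[\Pi=\prod_{n\in\M}\big(1\pm\cos(2\pi R\lambda_n-3\pi/4)\big)\geq0.\]
Both $\Pi$ and $\Pi\Sigma$ are trigonometric polynomials in the variables $R\lambda_n$, $n\in\M$, of degree at most $EN+1$ in each. The moduli of their coefficients sum to $\exp(O(N^2))$. If $c_1$ is small, Lemma~\ref{lem:edge} gives $\|\nu_b\|\geq R^{-1/4}$ for every non-zero frequency $b$ that occurs, the norm being that attached to $h_2$. By \eqref{eq:gauss}, the corresponding character has mean of modulus at most $\exp(-R^{1/2})$. Only the constant terms survive, and so
\[\E\,\Pi=1+o(1),\qquad \pm\E\,\Pi\Sigma=\frac12\sum_{n\in\M}\alpha_n(h_1)+o(1).\]
The event $|h_2|_\sigma>R^{1/4}$ has probability $O(\exp(-R^{1/3}))$, so it may be removed from both expectations. Hence there is an $h_2$ with $|h_2|_\sigma\leq R^{1/4}$ and $\pm\Sigma\geq c_2\sqrt N/3$. For this choice,
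\[|h-h_1|_\sigma\leq R^{-1/4}\qquad\text{and}\qquad\pm M_R(h)>c_2\sqrt N/4.\]

It follows that for each sign and each integer $j$, the open set
\[\bigcup_{R>j}\left\{h\in\mathcal O:\pm M_R(h)>c_2\sqrt N/4\right\}\]
is dense in $\mathcal O$. The intersection of these sets is residual. Since $M_R(h)$ is an average of $P_\D(R')/\sqrt{R'}$ over $|R'-R|\leq1$, every oval in the intersection satisfies Theorem~\ref{thm:baire}.

\end{document}
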